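\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{condition}{Condition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\diver}{div}

\title{\bf Time-Varying Ridge Losses and the Minimax Regret of High-dimensional Convex Bandits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A ridge loss depends on a $d$-dimensional decision through a single linear combination of its coordinates. If this combination is unknown but fixed, convex ridge losses can be minimized from bandit feedback with regret $\tilde O(d\sqrt T)$ over $T$ rounds, as if they were linear. Lattimore (2021) proved this and asked whether it remains true when the combination changes between rounds. We show that it does not. Against an adaptive adversary, we prove a lower bound of order $d^{3/2}\sqrt T$ on every convex body, once $T$ exceeds a fixed power of $d$. This matches the upper bound for arbitrary convex losses up to logarithmic factors, and it holds even for hinge losses that share a minimizer. For independent and identically distributed ridge losses, and hence in the oblivious model in which the question was posed, we prove a lower bound of order $d^{4/3}\sqrt T$ on the Euclidean ball.
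\end{abstract}

\section{Introduction}

Many sequential decision problems reveal only the cost of the decision that was taken. In bandit convex optimization \citep{kleinberg,flaxman}, a learner picks points $X_1,\dots,X_T$ in a convex body $K\subset\R^d$. After each pick it sees the single number $f_t(X_t)$, where $f_t$ is an unknown convex loss. The learner is judged by its regret, which is its total loss in excess of that of the best fixed point. Up to logarithmic factors, the optimal regret for linear losses is $d\sqrt T$ \citep{dani,bck}. For general convex losses, a sequence of improvements \citep{ble,lat20} has led to the upper bound $d^{3/2}\sqrt T$ \citep{bjlr}.

The losses used for linear prediction lie between these two classes. Hinge, absolute and logistic losses are all \emph{ridge functions},
\begin{equation}\label{eq:ridge}
f_t(x)=g_t(\ip{\theta_t}{x}),
\end{equation}
where $g_t$ is convex and $\theta_t$ is the feature vector of the $t$th example. Each such loss ignores all but one direction of its input, so one might expect the regret to behave as in the linear case. \citet{lat21} proved that it does when $\theta_t=\theta$ is unknown but constant in time. Feature vectors usually change from one example to the next, however, and a constant direction does not even cover adversarial linear losses. Lattimore left the case of varying directions open. His paper records that an earlier version had claimed the extension, and that the argument fails because ridge functions are not closed under averaging.

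In this paper, we show that the extension is false. For an adversary that may react to the learner's past actions, we determine the optimal regret up to logarithmic factors. It is $d^{3/2}\sqrt T$ on every convex body, the same as for unrestricted convex losses. For an adversary that draws its losses independently from one distribution, we prove a lower bound of order $d^{4/3}\sqrt T$. To our knowledge, no lower bound above $d\sqrt T$ was previously known for ridge losses in either model.

An adversary restricted to \eqref{eq:ridge} can randomize, and so it can imitate an average of ridge functions. Such averages are a small class. For instance, the only norms among them are those that embed isometrically in $L_1$. Our main task is therefore to hide a minimizer inside this class. We do so with random linear constraints that are always satisfied at a hidden point, but whose average violation at a typical point is almost the same as if there were no hidden point.

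Section~\ref{sec:construction} describes the two adversaries, and Section~\ref{sec:related} compares them with earlier constructions. Section~\ref{sec:theory} states the regret bounds. Section~\ref{sec:discussion} discusses what remains open. The appendix contains all proofs.

\section{Ridge losses with a hidden minimizer}\label{sec:construction}

We write $|\cdot|$ for the Euclidean norm and $\mathbb B$ for the unit ball of $\R^d$. A \emph{hinge} is a function $x\mapsto(\ip{\theta}{x}-\beta)_+$. Each of our losses is a small random ridge function plus a random constant $\xi_t$, and so is again a ridge function. The constants $\xi_t$ are independent, with density
\begin{equation}\label{eq:noise}
p(v)\propto\chi(v)^4,\qquad \chi(v)=\big(v(1/2-v)\big)_+ .
\end{equation}
This density is supported on $[0,1/2]$ and has finite Fisher information.

\subsection{Planted hinges}\label{sec:planted}

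Affine changes of coordinates preserve hinges. By John's theorem we may therefore assume that
\[
\sqrt d\,\mathbb B\subseteq K\subseteq d^{3/2}\,\mathbb B .
\]
Fix a hidden point $x^*\in\{-1,1\}^d\subset K$ and a center $m$ with $|m|\le\sqrt d/2$. Let $z=x^*-m$ and $R=2\sqrt d$, so that $\sqrt d/2\le|z|\le R$.

For each offset $b\in[1,R]$, define the random variable
\[
\alpha_b=\begin{cases}
b/R&\text{with probability }R^2/(R^2+b^2),\\
-R/b&\text{with probability }b^2/(R^2+b^2).
\end{cases}
\]
It has mean zero and variance one. Let $G\sim N(0,I_d)$ be independent of $\alpha_b$, let $G^\perp$ be its projection onto $z^\perp$, and put
\[
w_b=\Big(G^\perp+\alpha_b\frac{z}{|z|}\Big)\,1\{|G|\le R\}.
\]
Apart from the truncation, $w_b$ has the mean and covariance of a standard Gaussian vector. Unlike a Gaussian vector, it always satisfies $\ip{w_b}{z}\le b$. The average loss that we imitate is
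\begin{equation}\label{eq:F}
\begin{split}
F_{x^*,m}(x)={}&\int_1^R\E\big(\ip{w_b}{x-m}-b\big)_+\,db
+\Big(\frac14-\frac{\ip{z}{x-m}}{d}\Big)_+\\
&+d^{3/2}\sum_{i=1}^d\big\{(x_i-1)_++(-x_i-1)_+\big\}.
\end{split}
\end{equation}

The three terms play different roles. The first makes it expensive to move away from $m$ in a typical direction. The second makes it suboptimal to stay at $m$. The third makes it expensive to move far outside the cube, which lets us treat every convex body. Every hinge that appears in \eqref{eq:F} vanishes at $x^*$.

Formula \eqref{eq:F} integrates hinges against a measure of total mass $(R-1)+1+2d\le4d$. We have $|w_b|\le4\sqrt d$, and $|x-m|\le2d^{3/2}$ on $K$, so each of these hinges is at most $8d^3$ on $K$. Sample one from the normalized measure and multiply it by the total mass. This gives a random hinge $H$, whose law we denote by $\mathcal H(x^*,m)$, such that
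\begin{equation}\label{eq:H}
\E H(x)=F_{x^*,m}(x),\qquad H(x^*)=0,\qquad 0\le H\le32d^4\ \text{ on }K.
\end{equation}

\subsection{Re-centering}

The function \eqref{eq:F} hides $x^*$ only while the learner cannot find a direction that is well correlated with $x^*-m$. The adversary maintains this by taking $m$ to be the posterior mean of $x^*$. It also conditions on a few extra bits, chosen to keep the posterior sub-Gaussian around its mean.

Algorithm~\ref{alg:adv} gives the details. Its transcript contains the actions, the observed losses and the extra bits. The learner is not shown the bits. Posteriors are computed under the uniform prior on $\{-1,1\}^d$. They do not depend on the learner's policy, because the law of each action is determined by the preceding transcript.

\begin{algorithm}[ht]
\caption{Adaptive adversary with hidden point $x^*\in\{-1,1\}^d$ and scale $\Delta>0$}
\label{alg:adv}
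\begin{algorithmic}
\FOR{$t=1,\dots,T$}
\STATE Let $\nu$ be the posterior given the transcript, and let $m$ be its mean.
\WHILE{some set $D=\{y\in\{-1,1\}^d:\ip{v}{y-m}\ge s\}$ with $|v|=1$ and $s>0$ has $\nu(D)>e^{1-s^2/4}$}
\STATE Take the first such $D$ in a fixed ordering of the subsets of $\{-1,1\}^d$.
\STATE Append the bit $1\{x^*\in D\}$ to the transcript, and update $\nu$ and $m$.
\ENDWHILE
\STATE Set $m_t=m$. If $|m_t|\le\sqrt d/2$, draw $H_t\sim\mathcal H(x^*,m_t)$. Otherwise set $H_t=0$.
\STATE Play $f_t=\xi_t+\Delta H_t$, and append $(X_t,f_t(X_t))$ to the transcript.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\subsection{Independent losses}\label{sec:iid}

An oblivious adversary cannot compute the posterior, so here we hide a whole subspace. Let $K=2\mathbb B$, $k=\lfloor d/2\rfloor$ and $\lambda=d^{1/3}$. Given $A\in\R^{k\times d}$ and $a\in\R^d$, define
\begin{equation}\label{eq:Psi}
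\Psi(x)=\Big(1,\ \frac{\lambda Ax}{\sqrt d},\ 1-\frac{\ip{a}{x}}{\sqrt d}\Big)\in\R^{k+2},
\qquad F(x)=|\Psi(x)|.
\end{equation}
With independent $G_t\sim N(0,I_{k+2})$ and a scale $\Delta>0$, the losses are
\begin{equation}\label{eq:iid}
h_t(x)=\Delta\,|\ip{G_t}{\Psi(x)}|,\qquad
f_t=\xi_t+h_t\,1\Big\{\max_Kh_t\le\tfrac12\Big\}.
\end{equation}
Since $\Psi$ is affine, $h_t$ is the absolute residual of a linear regression with Gaussian features. To make $F$ small, the learner has to find $a$. But $a$ has little effect on $F$ away from the unknown kernel of $A$.

\section{Related Work}\label{sec:related}

The closest work is that of \citet{lat21}, who proved the bound $O(d\sqrt T\log(T\operatorname{diam}K))$ for Lipschitz ridge losses with a fixed direction and posed the question studied here. \citet{saha} allow the inner function to vary over time but assume that the learner knows it. In our setting $\theta_t$ is never revealed.

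Lower bounds above $d\sqrt T$ are known when the adversary may use general convex losses. \citet{rh} proved a bound of order $d^{4/3}\sqrt T$ for a fixed loss observed with noise. In their construction, an unknown matrix defines a tube outside of which an unknown target is hard to detect. Our function \eqref{eq:Psi} uses this idea, with the same exponent, and we also follow them in measuring progress by Fisher information. What we add is an instance that is an average of ridge functions, together with a short direct analysis of it.

The exponent $3/2$ for general convex losses was conjectured by \citet{ble}. \citet{bls} hid a minimizer behind a quadratic loss to show that the usual information-ratio analysis cannot improve on this exponent. \citet{hz} report that a 2026 note by the author mt0-svg turns that construction into a lower bound of order $d^{3/2}\sqrt T/\log d$ on quantiles of the regret, for every convex body. We know the note only through this report. Thus neither the exponent nor the hidden-minimizer geometry is ours. Our contribution is to attain them with one hinge per round. The resulting bound holds in expectation against a fixed comparator and has no logarithmic loss.

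Several of our tools come from other areas. The vectors $w_b$ are an instance of quiet planting \citep{kz}, carried out by matching Gaussian moments along a hidden direction as in \citet{dks}. In our case only two moments can be matched. The third is controlled by letting the law of $\alpha_b$ depend on the offset. Conditioning on a little information in order to obtain a concentrated measure is an idea found in \citet{austin} and \citet{eldan}, and we prove the elementary version that we need. Conditioning a Gaussian matrix on adaptively chosen matrix--vector products is a standard device in query lower bounds \citep{ser}.

\section{Theoretical Guarantees}\label{sec:theory}

This section gives finite-horizon lower bounds that hold for every learner, with no restriction on computation.

\subsection{Problem Setup and Notation}

Let $K\subset\R^d$ be compact and convex with nonempty interior. In round $t$ the adversary picks a loss $f_t$. The learner picks $X_t\in K$, possibly at random, as a function of its previous actions and observations. It then observes $Y_t=f_t(X_t)$ exactly. The losses must satisfy the following condition.

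\begin{condition}\label{cond:ridge}
Each $f_t$ maps $K$ into $[0,1]$ and has the form $f_t(x)=g_t(\ip{\theta_t}{x})$, where $\theta_t$ is a unit vector and $g_t:\R\to\R$ is convex.
\end{condition}

An adversary is \emph{adaptive} if $f_t$ may depend on $X_1,\dots,X_{t-1}$ and on private randomness. It is \emph{oblivious} if it fixes the whole sequence in advance. As in \citet{lat21}, the regret is
\[
\Reg_T=\max_{x\in K}\ \E\sum_{t=1}^T\big\{f_t(X_t)-f_t(x)\big\}.
\]
We write $\mathcal R^{\rm ad}_T(K)$ and $\mathcal R^{\rm ob}_T(K)$ for its minimax value against the two kinds of adversary under Condition~\ref{cond:ridge}. Our lower bounds remain true if the maximum is moved inside the expectation, or if independent noise is added to the observations.

The letters $c$, $C$ and $d_0$ denote positive universal constants, whose values may change from line to line. The notation $\tilde O$ and $\tilde\Theta$ hides logarithmic factors.

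\subsection{Results}

Our main result analyzes Algorithm~\ref{alg:adv}.

\begin{theorem}\label{thm:adaptive}
Let $d\ge d_0$ and $T\ge d^{21}$. For every convex body $K\subset\R^d$,
\[
\mathcal R^{\rm ad}_T(K)\ \ge\ c\,d^{3/2}\sqrt T .
\]
The bound holds even if every $f_t$ is a constant plus a hinge, and all $T$ hinges vanish at one point of $K$ that is fixed before the game.
\end{theorem}

In particular, the difficulty does not come from disagreement between the losses, since one point minimizes all of them.

\citet{bjlr} prove that regret $\tilde O(d^{3/2}\sqrt T)$ is attainable on any convex body, for arbitrary convex losses $f_t:K\to[0,1]$ chosen by an adaptive adversary. Together with Theorem~\ref{thm:adaptive}, this determines the minimax rate.

\begin{corollary}
For $d\ge d_0$, $T\ge d^{21}$ and every convex body $K\subset\R^d$,
\[
\mathcal R^{\rm ad}_T(K)=\tilde\Theta\big(d^{3/2}\sqrt T\big).
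\]
\end{corollary}

The same rate then holds for every class between ridge losses and general convex losses. For example, if each loss depends on $j$ linear combinations that may change over time, then the rate is the same for all $1\le j\le d$.

The question of \citet{lat21} was stated for oblivious adversaries and Lipschitz losses. The next theorem answers it under exactly those assumptions.

\begin{theorem}\label{thm:iid}
Let $d\ge d_0$ and $T\ge d^{10}$, and let $K=\mathbb B$. For every learner there is a distribution over $1$-Lipschitz losses satisfying Condition~\ref{cond:ridge} such that, when $f_1,\dots,f_T$ are drawn from it independently,
\[
\Reg_T\ \ge\ c\,d^{4/3}\sqrt T .
\]
Each loss is a constant plus the absolute value of an affine function. Consequently $\mathcal R^{\rm ob}_T(\mathbb B)\ge c\,d^{4/3}\sqrt T$.
\end{theorem}

Taking $T=d^{10}$ shows that no bound of the form $d\sqrt T\,\mathrm{polylog}(d,T)$ holds for varying directions. This is so even when the directions are sampled independently from a fixed distribution.

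\section{Discussion}\label{sec:discussion}

We have shown that the linear-bandit rate for ridge losses depends on the direction being shared across rounds. If an adaptive adversary may change it, losses that each depend on one direction are as hard as arbitrary convex losses, up to logarithmic factors. If the directions are merely sampled independently, the regret can still be larger than in the linear case by a power of $d$.

Our results do not determine the exact exponent for oblivious adversaries. They place it between $4/3$ and $3/2$. The proof of Theorem~\ref{thm:adaptive} does not extend to that case, because the center $m_t$ is computed from the learner's actions.

We have also made no attempt to optimize the conditions $T\ge d^{21}$ and $T\ge d^{10}$. They serve only to make a single random ridge function small compared with the noise $\xi_t$. It would be interesting to know whether ridge structure helps at shorter horizons.

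\appendix
\section{Proofs}

Throughout, $Z$ is a standard normal variable, $\varphi$ is its density, and $I(\cdot\,;\cdot)$ is mutual information in nats. We use the Gaussian tail bound $\Pr(|G|>2\sqrt d)\le e^{-d/2}$ for $G\sim N(0,I_d)$.

\subsection{Proof of Theorem~\ref{thm:adaptive}}

The proof has three steps. We first show that $F_{x^*,m}$ is close to a function that does not involve $x^*$. We then show that one observation reveals little more than its conditional mean. Finally, we bound the information in the extra bits of Algorithm~\ref{alg:adv}.

For $x\in K$, write $r=|x-m|$ and define
\[
F^0_m(x)=\int_1^R\E(rZ-b)_+\,db+\frac14+d^{3/2}\sum_{i=1}^d(|x_i|-1)_+ .
\]

\begin{lemma}[Hiding the minimizer]\label{lem:hide}
Let $x^*\in\{-1,1\}^d$, $|m|\le\sqrt d/2$ and $x\in K$. Let $\tau=\ip{x-m}{x^*-m}/r$, with $\tau=0$ if $r=0$. Then
\begin{align}
|F_{x^*,m}(x)-F^0_m(x)|&\le\frac{Cr}{d}\,(1+\tau^4),\label{eq:hide}\\
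F^0_m(x)&\ge\max\{1/4,\ r^2/64\}.\label{eq:growth}
\end{align}
\end{lemma}

\begin{proof}
Both claims are immediate when $r=0$, so let $r>0$. Put $u=x-m$ and $z=x^*-m$. The third terms of $F_{x^*,m}$ and $F^0_m$ agree, and the second terms differ by at most $r|\tau|/d$. It remains to compare the two integrals.

Let $s=\ip{u}{z}/|z|$ and $\rho=(r^2-s^2)^{1/2}$. Since $|z|\ge\sqrt d/2$,
\begin{equation}\label{eq:s}
|s|\le2r|\tau|/\sqrt d .
\end{equation}
Without the truncation in $w_b$, the variable $\ip{w_b}{u}$ has the law of $\rho Z+s\alpha_b$, whose second moment is $r^2$. By the Cauchy--Schwarz inequality, removing the truncation changes the integral by at most $Rre^{-d/4}\le Cr/d$. Also, $rZ$ has the law of $\rho Z+sZ'$, where $Z'$ is an independent copy of $Z$. So it suffices to bound $\int_1^R|\delta_b|\,db$, where
\[
\delta_b=\E(\rho Z+s\alpha_b-b)_+-\E(\rho Z+sZ'-b)_+ .
\]

\paragraph{Case 1: $|s|>r/2$.}
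By \eqref{eq:s}, $|\tau|>\sqrt d/4$. Both expectations in $\delta_b$ lie in $[0,r]$, so
\[
\int_1^R|\delta_b|\,db\le2\sqrt d\,r\le Cr\tau^4/d .
\]

\paragraph{Case 2: $|s|\le r/2$.}
Here $\rho\ge r/2$. Let $\psi(v)=\E(Z+v)_+$. Then $\psi''=\varphi$, so $|\psi'''(v)|=|v|\varphi(v)$ and $|\psi''''|\le1$. We have
\[
\delta_b=\rho\,\E\,\psi\Big(\frac{s\alpha_b-b}{\rho}\Big)-\rho\,\E\,\psi\Big(\frac{sZ'-b}{\rho}\Big).
\]
The first two moments of $\alpha_b$ and $Z'$ agree. For $1\le b\le R$, direct calculation gives
\[
|\E\alpha_b^3|=\frac Rb-\frac bR\le\frac Rb,\qquad
\E\alpha_b^4=\frac{R^2}{b^2}-1+\frac{b^2}{R^2}\le\frac{R^2}{b^2}.
\]
Expand $\psi$ around $-b/\rho$ to third order, with a fourth-order remainder. This yields
\[
|\delta_b|\le\frac{|s|^3}{6\rho^2}\cdot\frac Rb\cdot\frac b\rho\,\varphi\Big(\frac b\rho\Big)
+\frac{s^4}{24\rho^3}\Big(\frac{R^2}{b^2}+3\Big).
\]
Integrating over $b\in[1,R]$ and using $3\le3R^2/b^2$ and \eqref{eq:s}, we get
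\[
\int_1^R|\delta_b|\,db\le\frac{R|s|^3}{12\rho^2}+\frac{R^2s^4}{6\rho^3}
\le\frac{Cr}{d}\,(|\tau|^3+\tau^4).
\]
This proves \eqref{eq:hide}.

For \eqref{eq:growth}, the bound $F_m^0\ge1/4$ is clear, and it covers $r\le4$. If $4\le r\le2R$, the offsets $b\in[1,r/2]$ contribute at least $(r/2-1)\,r\,\E(Z-1/2)_+\ge r^2/64$. If $r\ge2R$, then $x$ is at distance at least $r-R\ge r/2$ from the cube $[-1,1]^d$, because the cube contains $m$ and has diameter $R$. The third term of $F^0_m$ is then at least $d^{3/2}r/2$, which is at least $r^2/4$ because $r\le2d^{3/2}$.
\end{proof}

The learner observes the value of one random hinge, and its distribution could in principle reveal more than its mean does. The next lemma shows that the difference is of fourth order in the size of the hinge.

\begin{lemma}\label{lem:noise}
Let $V$ take finitely many values, and let $U$ take values in $[0,\epsilon]$, where $0<\epsilon\le1/2$. Let $\xi$ have density \eqref{eq:noise} and be independent of $(U,V)$. Then
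\[
I(V;U+\xi)\le C\Var\big(\E[U\mid V]\big)+C\epsilon^4 .
\]
\end{lemma}

\begin{proof}
Subtract $\E U$ from $U$, so that $\E U=0$, $|U|\le\epsilon$ and $U+\xi\in[-1/2,1]$. The density $p$ is twice continuously differentiable on $\R$, with $|p'|\le C\chi^3$ and $|p''|\le C\chi^2$. The function $\chi$ is bounded and $1$-Lipschitz. By Taylor's theorem, the conditional density $p_V(v)=\E[p(v-U)\mid V]$ satisfies
\[
|p_V(v)-p(v)|\le C\,|\E[U\mid V]|\,\chi(v)^3+C\epsilon^2(\chi(v)+\epsilon)^2 .
\]
Let $q$ be the mixture of $p$, with weight $1-\epsilon^4$, and the uniform density on $[-1/2,1]$, with weight $\epsilon^4$. On that interval $q\ge c(\chi^4+\epsilon^4)$ and $|q-p|\le C\epsilon^4$. Hence
\[
(p_V-q)^2/q\le C\,\E[U\mid V]^2+C\epsilon^4
\]
pointwise. The lemma follows from $I(V;U+\xi)\le\E\,\mathrm{KL}(p_V\,\|\,q)\le\E\int(p_V-q)^2/q$.
\end{proof}

Now let $x^*$ be uniform on $\{-1,1\}^d$, and run Algorithm~\ref{alg:adv} against a fixed learner. Let $\mathcal F_t$ be generated by $X_t$ and the transcript at the end of the while loop in round $t$. Given that transcript, $X_t$ is independent of $x^*$. So the posterior given $\mathcal F_t$ is the one computed by the algorithm, and its mean is $m_t$. Define
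\[
I_{\rm obs}=\sum_{t=1}^TI(x^*;Y_t\mid\mathcal F_t).
\]

\begin{lemma}\label{lem:bits}
The while loop always terminates. For every $t$ and every $\mathcal F_t$-measurable unit vector $v$,
\[
\E\big[\ip{v}{x^*-m_t}^8\mid\mathcal F_t\big]\le C
\qquad\text{and}\qquad
\E|m_t|^2\le4I_{\rm obs}.
\]
\end{lemma}

\begin{proof}
Consider one pass through the loop, with set $D$, threshold $s$ and $\pi=\nu(D)$. We have $\pi>0$, and $\pi<1$ because $m$ is the mean of $\nu$. So the support of $\nu$ shrinks strictly, and there are at most $2^d$ passes. When the loop ends,
\[
\Pr\big(|\ip{v}{x^*-m_t}|\ge s\mid\mathcal F_t\big)\le2e^{1-s^2/4}\qquad\text{for all }s>0,
\]
which gives the moment bound.

The bit appended in one pass has conditional entropy at most $\pi\log(e/\pi)\le\pi s^2/4$. With conditional probability $\pi$ the bit equals one, and then the posterior mean moves by at least $s$. Thus the information in the bit is at most one quarter of the expected squared change in the posterior mean.

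Pad each round with constant bits so that it has exactly $2^d$ of them. Along the transcript, the posterior mean is then a bounded martingale of fixed length that starts at $0$. Let $m_{\rm end}$ be its final value, and let $M=\E|m_{\rm end}|^2$. The expected squared increments of the martingale sum to $M$. By the chain rule,
\[
I(x^*;\text{transcript})\le I_{\rm obs}+M/4 .
\]
Under the uniform law $\nu_0$ we have $\E e^{\ip{w}{x^*}}\le e^{|w|^2/2}$ for all $w$. The variational formula for relative entropy, applied with $w$ equal to the mean of a law $\nu$, gives $\mathrm{KL}(\nu\,\|\,\nu_0)\ge|w|^2/2$. Applying this to the final posterior shows that $M/2\le I_{\rm obs}+M/4$. Hence $\E|m_t|^2\le M\le4I_{\rm obs}$.
\end{proof}

We now combine the three lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:adaptive}]
Let $\Delta=c_0d^{3/2}T^{-1/2}$, where $c_0\le1/64$ is a universal constant chosen below, and let $\epsilon=32d^4\Delta$. The constants $C$ in this proof do not depend on $c_0$. Since $T\ge d^{21}$,
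\[
\epsilon\le1/2\qquad\text{and}\qquad T\epsilon^4\le Cc_0^4\,d .
\]
By \eqref{eq:H}, the losses satisfy Condition~\ref{cond:ridge}, and $f_t(x^*)=\xi_t$.

Call round $t$ \emph{active} if $|m_t|\le\sqrt d/2$, and define
\[
\Gamma=\sum_{t=1}^T\E\big[F^0_{m_t}(X_t)\,1\{t\text{ is active}\}\big].
\]
Write $r_t=|X_t-m_t|$. In an active round, \eqref{eq:hide} and the moment bound of Lemma~\ref{lem:bits} give
\begin{equation}\label{eq:L2}
\E\Big[\big(F_{x^*,m_t}(X_t)-F^0_{m_t}(X_t)\big)^2\,\Big|\,\mathcal F_t\Big]\le\frac{Cr_t^2}{d^2}.
\end{equation}

We first use this to bound the regret. By \eqref{eq:growth}, $r_t\le16F^0_{m_t}(X_t)$. So for $d\ge d_0$, \eqref{eq:L2} implies $\E[F_{x^*,m_t}(X_t)\mid\mathcal F_t]\ge F^0_{m_t}(X_t)/2$. Inactive rounds contribute no regret. Therefore
\begin{equation}\label{eq:regGamma}
\E\sum_{t=1}^T\big\{f_t(X_t)-f_t(x^*)\big\}\ge\Delta\Gamma/2 .
\end{equation}

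We next use \eqref{eq:L2} to bound the information. In an inactive round, $Y_t=\xi_t$ carries none. In an active round, apply Lemma~\ref{lem:noise} conditionally on $\mathcal F_t$, with $V=x^*$ and $U=\Delta H_t(X_t)$. Here $\E[U\mid V]=\Delta F_{x^*,m_t}(X_t)$. By \eqref{eq:L2} and \eqref{eq:growth}, its variance is at most $C\Delta^2d^{-2}F^0_{m_t}(X_t)$. Summing over the rounds,
\[
I_{\rm obs}\le C\Delta^2d^{-2}\,\Gamma+CT\epsilon^4\le Cc_0^2\,d\,(\Gamma/T+1).
\]

Suppose that $\Gamma\le T/8$. For $c_0$ small enough, Lemma~\ref{lem:bits} then gives $\E|m_t|^2\le d/16$ for all $t$. By Markov's inequality, each round is active with probability at least $3/4$. Since $F^0_m\ge1/4$, this gives $\Gamma\ge3T/16$, a contradiction.

Hence $\Gamma>T/8$, and the right side of \eqref{eq:regGamma} is at least $c_0d^{3/2}\sqrt T/16$. The left side is an average over $x^*$, so some fixed value of $x^*$ attains this bound.
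\end{proof}

\subsection{Proof of Theorem~\ref{thm:iid}}

We work on $K=2\mathbb B$ with the notation of Section~\ref{sec:iid}, and rescale at the end. Let $\Delta=c_0d^{4/3}T^{-1/2}$, where $c_0\le1$ is a small universal constant. Again the constants $C$ do not depend on $c_0$. Let $A$ and $a$ have independent standard normal entries.

We first study the \emph{untruncated game}, in which the learner observes $Y_t=\xi_t+h_t(X_t)$. The plan is to reveal $A$ and $a$ exactly along every direction in which $A$ has been explored well. We show that there are few such directions, and that little is learned about $a$ in the others.

The variable $h_t(x)$ has the law of $\Delta F(x)|Z|$. So given $(A,a)$ and the past, $Y_t$ has density $q_{\Delta F(X_t)}$, where
\[
q_\phi(y)=\E\,p(y-\phi|Z|).
\]
For every $\phi>0$, this density is positive exactly on $(0,\infty)$. Both $q_\phi$ and $\partial_\phi q_\phi(y)=-\E[|Z|\,p'(y-\phi|Z|)]$ are bounded and continuous. We have $\int\partial_\phi q_\phi=0$, and the Cauchy--Schwarz inequality gives $\int(\partial_\phi q_\phi)^2/q_\phi\le\int(p')^2/p\le C$. Let $\ell_t$ be $\partial_\phi\log q_\phi(Y_t)$ evaluated at $\phi=\Delta F(X_t)$. Given $(A,a)$ and the past, $\ell_t$ therefore has mean zero and variance at most $C$.

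Define the likelihood $L_t(A,a)=\prod_{j\le t}q_{\Delta F(X_j)}(Y_j)$ and the scores
\[
S_t=\nabla_A\log L_t=\Delta\sum_{j\le t}\ell_j\nabla_AF(X_j),\qquad
\sigma_t=\nabla_a\log L_t=\Delta\sum_{j\le t}\ell_j\nabla_aF(X_j).
\]
For any orthogonal projector $P$ on $\R^d$, differentiating \eqref{eq:Psi} gives
\begin{equation}\label{eq:grad}
\|\nabla_AF(x)\,P\|\le\frac{\lambda|Px|}{\sqrt d},\qquad
|P\,\nabla_aF(x)|=\frac{|Px|}{\sqrt d}\cdot\frac{|1-\ip ax/\sqrt d|}{F(x)}\le\frac{|Px|}{\sqrt d},
\end{equation}
where $\|\cdot\|$ is the Frobenius norm. In particular, the scores are square integrable. For fixed data, $L_t$ is positive and bounded, with a bounded continuous gradient.

For the analysis we maintain a $\sigma$-field $\G$ and a $\G$-measurable orthogonal projector $P$. Initially $P=I_d$, and $\G$ contains only the learner's random seed. Before round $t$, we repeat the following step for as long as possible.
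\begin{quote}
If a unit vector $e$ in the range of $P$ has $\E[|S_{t-1}e|^2\mid\G]>k$, then choose one measurably. Add $Ae$ and $\ip ae$ to $\G$, and replace $P$ by $P-ee^\top$.
\end{quote}
We say that this step \emph{reveals} $e$. The total number $N$ of revealed vectors is at most $d$. Let $\G_t$ and $P_t$ be the values of $\G$ and $P$ when the repetition stops. The action $X_t$ is $\G_t$-measurable. After the round we add $Y_t$ to $\G$. None of this changes the learner's behavior.

\begin{lemma}\label{lem:stein}
Let $d\ge d_0$. At any stage of the procedure before round $t$, every $\G$-measurable unit vector $e$ in the range of $P$ satisfies
\begin{equation}\label{eq:amom}
\E[\ip ae^2\mid\G]\le2+\E[\ip{\sigma_{t-1}}{e}^2\mid\G].
\end{equation}
Moreover,
\begin{equation}\label{eq:hardy}
\E\Big[\frac{|P_tX_t|^2}{F(X_t)^2}\,\Big|\,\G_t\Big]\le\frac{C}{\lambda^2}
\qquad\text{and}\qquad
\lambda|P_tX_t|\le C\,\E[F(X_t)\mid\G_t].
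\end{equation}
\end{lemma}

\begin{proof}
Given $\G$, the components $A(I_d-P)$ and $(I_d-P)a$ are known. The remaining components $(AP,Pa)$ have density proportional to $L_{t-1}$ with respect to the standard Gaussian measure on the space in which they lie. This follows by induction. An observation multiplies the density by one likelihood factor. Revealing $e$ conditions on some coordinates in a $\G$-measurable orthonormal basis, and the Gaussian measure is a product measure in that basis.

Let $W=Ae$ and $V=S_{t-1}e$. Let $\zeta:\R^k\to\R^k$ be a $\G$-measurable smooth vector field with bounded derivative. Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
\E[\diver\zeta(W)\mid\G]=\E[\ip{\zeta(W)}{W-V}\mid\G].
\end{equation}
The choice $\zeta(W)=W$ shows that $\E[\ip{W}{W-V}\mid\G]=k$. Equivalently,
\begin{equation}\label{eq:pyth}
\E[|W|^2\mid\G]+\E[|W-V|^2\mid\G]=2k+\E[|V|^2\mid\G].
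\end{equation}
The same identity holds for the scalars $\ip ae$ and $\ip{\sigma_{t-1}}e$, with $k$ replaced by $1$. This proves \eqref{eq:amom}.

For \eqref{eq:hardy} we may assume $P_tX_t\ne0$. Take $\G=\G_t$ and $e=P_tX_t/|P_tX_t|$. The repetition has stopped, so $\E[|V|^2\mid\G_t]\le k$. Then \eqref{eq:pyth} gives $\E[|W-V|^2\mid\G_t]\le3k$. The vector $U=AX_t/|P_tX_t|$ equals $W$ plus a $\G_t$-measurable vector. For $\eta>0$, apply \eqref{eq:ibp} to $\zeta=U/(|U|^2+\eta)$, which satisfies
\[
\diver\zeta\ge\frac{k-2}{|U|^2+\eta},\qquad|\zeta|^2\le\frac1{|U|^2+\eta}.
\]
By the Cauchy--Schwarz inequality, $\E[(|U|^2+\eta)^{-1}\mid\G_t]\le3k/(k-2)^2\le C/d$. Now let $\eta\to0$ and use $F(X_t)\ge\lambda|P_tX_t||U|/\sqrt d$. This gives the first part of \eqref{eq:hardy}. The second part follows from the first by Jensen's inequality.
\end{proof}

\begin{lemma}\label{lem:untruncated}
If $c_0$ is small enough and $d\ge d_0$, then every learner in the untruncated game satisfies
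\[
\sum_{t=1}^T\E F(X_t)\ge\frac{21}{20}\,T .
\]
\end{lemma}

\begin{proof}
We may assume that $\sum_t\E F(X_t)\le2T$. Define
\[
J_A=\Delta^2\sum_{t=1}^T\E\big[\ell_t^2\,\|\nabla_AF(X_t)P_t\|^2\big],\qquad
J_a=\Delta^2\sum_{t=1}^T\E\big[\ell_t^2\,|P_t\nabla_aF(X_t)|^2\big].
\]
By \eqref{eq:grad}, \eqref{eq:hardy} and $|X_t|\le2$,
\[
J_A\le C\Delta^2\,\frac{\lambda}{d}\sum_{t=1}^T\E F(X_t)\le Cc_0^2\,d^2 .
\]
On the event $|a|\le2\sqrt d$ we have $|1-\ip a{X_t}/\sqrt d|\le5$. The complement has probability at most $e^{-d/2}$. So \eqref{eq:grad} and \eqref{eq:hardy} also give
\[
J_a\le C\Delta^2T\Big(\frac1{d\lambda^2}+\frac{e^{-d/2}}d\Big)\le Cc_0^2\,d .
\]

Let $S$ and $\sigma$ denote the current scores, and follow the nonnegative quantity $\|SP\|^2$ through the procedure. It starts at zero. Since $\E[\ell_t\mid\G_t,A,a]=0$, the observation in round $t$ increases its expectation by exactly the $t$th term of $J_A$. Revealing $e$ decreases it by $|Se|^2$, whose conditional expectation exceeds $k$. Therefore
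\[
\E N\le J_A/k\le Cc_0^2\,d .
\]

Fix $t$, and write $\sum_e$ for a sum over the vectors revealed before $X_t$ is played. The same accounting for $|P\sigma|^2$ gives
\begin{equation}\label{eq:abudget}
\E\sum_e\ip\sigma e^2+\E|P_t\sigma_{t-1}|^2\le J_a ,
\end{equation}
where in each term $\sigma$ is the score at the time $e$ is revealed.

Let $e_t=P_tX_t/|P_tX_t|$, with $e_t=0$ if $P_tX_t=0$. The action $X_t$ has norm at most $2$. It lies in the span of $e_t$ and the revealed vectors, and these are orthogonal. By \eqref{eq:amom} and \eqref{eq:abudget},
\[
\E\ip a{X_t}^2\le4\,\E\Big[\sum_e\ip ae^2+\ip a{e_t}^2\Big]
\le4\,(2\E N+2+J_a)\le Cc_0^2\,d+8 .
\]
For $c_0$ small and $d\ge d_0$, this is at most $d/8$. Markov's inequality then gives $\ip a{X_t}\le\sqrt d/2$ with probability at least $1/2$. On that event $F(X_t)\ge\sqrt5/2$, and $F\ge1$ always. Hence $\E F(X_t)\ge1/2+\sqrt5/4>21/20$.
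\end{proof}

It remains to account for the truncation in \eqref{eq:iid} and to exhibit a good comparator.

\begin{proof}[Proof of Theorem~\ref{thm:iid}]
Below, $o(1)$ denotes a quantity that tends to zero as $d\to\infty$, uniformly over learners and over $T\ge d^{10}$. Let $\bar F=\max_KF$ and $\bar h_t=\max_Kh_t$. We have
\[
\bar F\le2+2(\lambda\|A\|_{\rm op}+|a|)/\sqrt d,\qquad \bar h_t\le\Delta|G_t|\bar F .
\]
The standard bound $\E\|A\|_{\rm op}^4\le Cd^2$ gives $\E\bar F^4\le C\lambda^4$, and so
\begin{equation}\label{eq:h4}
\E\bar h_t^4\le C\Delta^4d^2\lambda^4\le Cd^9/T^2 .
\end{equation}

Fix a learner, and extend its policy arbitrarily to observations larger than $1$. Run it against the losses \eqref{eq:iid} and in the untruncated game, with the same randomness. The two runs coincide unless some $\bar h_t$ exceeds $1/2$. By \eqref{eq:h4}, this has probability at most $Cd^9/T\le C/d$. By the Cauchy--Schwarz inequality, $\E F(X_t)$ differs between the runs by at most $C\lambda d^{-1/2}=o(1)$. So Lemma~\ref{lem:untruncated} shows that, against the losses \eqref{eq:iid},
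\[
\sum_{t=1}^T\E F(X_t)\ge\big(21/20-o(1)\big)\,T .
\]

Given $(A,a)$, the losses \eqref{eq:iid} are independent and identically distributed. Uniformly over $x\in K$, their mean at $x$ differs from $\E\xi_1+\sqrt{2/\pi}\,\Delta F(x)$ by at most $8\,\E[\bar h_1^4\mid A,a]$. By the first inequality in \eqref{eq:h4}, this error has expectation $o(1)\Delta$.

Let $a'$ be the projection of $a$ onto the kernel of $A$. Then $|a'|^2$ is chi-squared with $d-k\ge d/2$ degrees of freedom, so $|a'|^2\ge d/4$ with probability $1-o(1)$. In that case $x=\sqrt d\,a'/|a'|^2$ belongs to $K$ and has $F(x)=1$. Otherwise we use $F(0)=\sqrt2$. Thus $\E\min_KF\le1+o(1)$.

It follows that the regret, averaged over $(A,a)$, is at least
\[
\sqrt{2/\pi}\,\big(1/20-o(1)\big)\,\Delta T\ \ge\ c\,d^{4/3}\sqrt T
\]
for $d\ge d_0$. Some fixed $(A,a)$ attains this bound.

Finally, rescale $K$ to the unit ball. Each loss is a constant in $[0,1/2]$ plus the absolute value of an affine function, and that absolute value is at most $1/2$ on $\mathbb B$. The loss therefore satisfies Condition~\ref{cond:ridge} and is $1$-Lipschitz. Averaging over the independent draws, with the comparator held fixed, gives a deterministic sequence of losses with the same regret bound. This proves the claim about $\mathcal R^{\rm ob}_T(\mathbb B)$.
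\end{proof}

\end{document}
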